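# Half-chain Haag duality: a counterexample, and a short proof of the corrected theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keyl, Matsui, Schlingemann and Werner stated that every translation-invariant pure state of a quantum spin chain satisfies Haag duality for the two half-chains. We show that this statement is false, so it has no proof at full strength. A simple error-detecting code and Baire's theorem give translation-invariant pure states of every mean entropy in $[0,\log d)$, and duality fails whenever the mean entropy is positive. This also disproves the zero-entropy-density conjecture. We then give a short proof, without modular theory or recovery maps, of the sharp correct statement: a translation-invariant state satisfies half-chain duality if and only if its mean entropy vanishes. For pure states this equivalence is due to Liu and van Luijk.

## 1. Introduction

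Fix $d\ge2$. Let $\mathfrak A=\bigotimes_{\mathbb Z}M_d(\mathbb C)$, with subalgebras $\mathfrak A_\Lambda$ for $\Lambda\subset\mathbb Z$ and translations $\tau_j$. "Invariant" means translation invariant. For a state $\varphi$ with GNS triple $(\pi,\mathcal H,\Omega)$, put
$$\mathfrak M_L=\pi(\mathfrak A_{(-\infty,0]})'',\qquad \mathfrak M_R=\pi(\mathfrak A_{[1,\infty)})''.$$
Then $\mathfrak M_R\subset\mathfrak M_L'$, and *Haag duality* is the equality $\mathfrak M_R=\mathfrak M_L'$. For invariant $\varphi$, let $S_n$ be the von Neumann entropy of $n$ consecutive sites. The *mean entropy* is $s(\varphi)=\lim S_n/n$. Logarithms are natural.

### Previous results

The main theorem of [1] asserts:

> **(KMSW)** Every invariant pure state satisfies Haag duality.

The proof in [1] is known to contain a mistake, and a repair was proposed in [2]. Liu and van Luijk [3] review this history and regard (KMSW) as open. Duality is known when $\mathfrak M_R$ is of type I, and for the critical XY ground state [4].

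The best general result is [3, Theorem 2.2]: an invariant pure state satisfies Haag duality if and only if $s(\varphi)=0$. It is deduced from a criterion for general bipartitions. The proof of that criterion uses a duality formula for conditional entropy on von Neumann algebras and an approximate Petz recovery theorem.

Thus (KMSW) is equivalent to the *zero-entropy-density conjecture*, which says that $s(\varphi)=0$ for every invariant pure state. Farkas and Zimborás [5] showed that such states can have arbitrarily fast sublinear entropy growth. Fannes, Nachtergaele and Werner [6] showed that they are weak\* dense among invariant states.

### Results

**Theorem A.** Let $0\le c<\log d$, and let $K_c$ be the set of invariant states with $s\ge c$, in the weak\* topology. The invariant pure states with $s=c$ form a dense $G_\delta$ subset of $K_c$. In particular, such states exist.

Here "pure" means extremal among *all* states of $\mathfrak A$.

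**Theorem B.** An invariant state $\varphi$, pure or not, satisfies Haag duality if and only if $s(\varphi)=0$.

**Corollary.** For every $d\ge2$ and every $c\in(0,\log d)$, there is an invariant pure state of mean entropy $c$ with $\mathfrak M_R\ne\mathfrak M_L'$. Hence (KMSW) and the zero-entropy-density conjecture are both false.

Theorem A and the Corollary are new. They also contradict the duality theorem of [2] and the zero-entropy claim in [7].

In Theorem B, the new points are the proof, the removal of purity, and the exact formula (8) for $s(\varphi)$. The idea of using the conditional mutual information (5) comes from [3]. We deduce duality from its vanishing by finite-dimensional entropy inequalities and Hahn–Banach. No result of [1], [2] or [3] is used.

Sections 3 and 4 give a complete disproof of (KMSW) from textbook facts alone. Section 5 proves Theorem B.

## 2. Preliminaries

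### Standard facts

Facts (F1)–(F4) can be found in [8, 9]. We write $D(\rho\|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma)$ and $S(E|B)=S(EB)-S(B)$.

**(F1) Mean entropy.** For an invariant state, $S_{n+1}-S_n$ decreases to $s$, and $s=\inf_n S_n/n$. Hence $s$ is upper semicontinuous and $K_c$ is compact. The inequality
$$0\le S\Big(\sum_{j=1}^N p_j\rho_j\Big)-\sum_{j=1}^N p_jS(\rho_j)\le\log N$$
shows that mean entropy is affine, also on periodic states.

**(F2) Strong subadditivity.** $S(E|B)$ does not decrease when a channel is applied to $B$. If $Z$ is a classical register, then $S(E|ZB)$ is the average of $S(E|B)$ over the states conditioned on the value of $Z$.

**(F3) Pinsker's inequality.** $\|\rho-\sigma\|_1^2\le2D(\rho\|\sigma)$.

**(F4) Uhlmann and Fuchs–van de Graaf.** Let $\xi,\eta\in\mathcal H_1\otimes\mathcal H_2$ be unit vectors, with $\dim\mathcal H_1<\infty$. Suppose that $|\langle\xi,(a\otimes1)\eta\rangle|\le\varepsilon\|a\|$ for all $a$. Then their reduced states on $\mathcal H_2$ have fidelity $\|\sqrt\rho\sqrt\sigma\|_1\le\varepsilon$, and hence $\|\rho-\sigma\|_1\ge2-2\varepsilon$.

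The next fact is used only in Section 5.2.

**(F5) Frenkel's formula** [10, Theorem 6]. For finite-dimensional density matrices,
$$D(\rho\|\sigma)=\int_{\mathbb R}\frac{\operatorname{Tr}\big((1-u)\rho+u\sigma\big)_-}{|u|(u-1)^2}\,du=\frac12\int_0^\infty\big(\|\rho-t\sigma\|_1-|1-t|\big)\frac{dt}t .$$
The second form follows from the first by substituting $t=u/(u-1)$ on $u<0$ and on $u>1$.

### Conventions in the GNS space

Since $\mathfrak A$ is simple, we identify it with $\pi(\mathfrak A)$. We extend $\varphi$ to $B(\mathcal H)$ as the vector state of $\Omega$. Put
$$\mathfrak L_n=\mathfrak A_{[-n,0]},\qquad \mathfrak R_n=\mathfrak A_{[1,n]}.$$
For a normal functional $f$ on $B(\mathcal H)$, let $\|f\|_{\mathfrak N}$ be the norm of its restriction to a subalgebra $\mathfrak N$. Then
$$\|f\|_{\mathfrak R_n}\uparrow\|f\|_{\mathfrak M_R},\qquad \|f\|_{\mathfrak L_n'}\downarrow\|f\|_{\mathfrak M_L'}.\tag{1}$$
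The first limit is Kaplansky's density theorem. For the second, choose contractions $y_n\in\mathfrak L_n'$ with $f(y_n)=\|f\|_{\mathfrak L_n'}$. Any $\sigma$-weak cluster point is a contraction in $\bigcap_n\mathfrak L_n'=\mathfrak M_L'$ at which $f$ takes the limiting value.

For each $n$ we have $\mathcal H=\mathcal H_{[-n,n]}\otimes\mathcal K_n$, where the first factor is the finite-dimensional space of the spins in $[-n,n]$. By the Schmidt decomposition,
$$\mathfrak A_{[-n,n]}\Omega\subset\mathcal H_{[-n,n]}\otimes\mathcal H_E$$
for a finite-dimensional subspace $\mathcal H_E\subset\mathcal K_n$. We call $E$ the *exterior* of $[-n,n]$.

Let $f$ be a linear combination of vector states from $\mathfrak A_{[-n,n]}\Omega$, and put $R=[1,n]$. Then $\|f\|_{\mathfrak R_n}$ and $\|f\|_{\mathfrak L_n'}$ are the trace norms of its reduced matrices on $R$ and on $RE$, respectively. All entropies below are therefore entropies of finite matrices.

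## 3. Pure states with positive mean entropy

The idea is that a subspace of exponentially large dimension can consist of vectors that all look alike locally. A state supported on such subspaces can have large entropy, while every state it dominates has almost the same local expectations. This is an approximate form of purity, and Baire's theorem makes it exact.

Equation (2) below is the error-detection condition of Knill and Laflamme [11]. The codewords resemble those of permutation-invariant codes [12], but use only cyclic shifts. Bilaterally deterministic processes of positive entropy [13] are a classical relative of the resulting states.

**Lemma 1.** Let $\sigma$ be a density matrix on $\mathbb C^q$, and let $0\le h<S(\sigma)$. For all large $n$ there are a density matrix $\sigma_n$ and a projection $P_n$ of rank $\lceil e^{hn}\rceil$ on $(\mathbb C^q)^{\otimes n}$, such that $\sigma_n\to\sigma$ and
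$$P_n\,b^{(j)}P_n=\operatorname{Tr}(\sigma_nb)\,P_n\qquad(b\in M_q,\ 1\le j\le n).\tag{2}$$
Here $b^{(j)}$ is $b$ acting on the $j$th factor.

*Proof.* Choose a basis in which $\sigma=\operatorname{diag}(p_1,\dots,p_q)$. Choose integers $n_i\ge0$ with sum $n$ and $n_i/n\to p_i$, and put $\sigma_n=\operatorname{diag}(n_i/n)$.

Let $W$ be the set of words of length $n$ in which each letter $i$ occurs exactly $n_i$ times. By Stirling's formula, $|W|=e^{nS(\sigma)+o(n)}$. Cyclic shifts divide $W$ into at least $|W|/n$ orbits, which exceeds $\lceil e^{hn}\rceil$ for large $n$. The orbits $O$ give orthonormal vectors
$$v_O=|O|^{-1/2}\sum_{x\in O}|x\rangle .$$

Distinct words $x,y\in W$ have the same letter counts, so they differ in at least two positions. Hence $\langle x|b^{(j)}|y\rangle=0$. It follows that $\langle v_O,b^{(j)}v_{O'}\rangle=0$ for $O\ne O'$, and that
$$\langle v_O,b^{(j)}v_O\rangle=\frac1{|O|}\sum_{x\in O}b_{x_jx_j}.$$
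By cyclic invariance this number does not depend on $j$. It therefore equals its average over $j$, which is $\sum_i(n_i/n)b_{ii}=\operatorname{Tr}(\sigma_nb)$. Let $P_n$ project onto the span of any $\lceil e^{hn}\rceil$ of the $v_O$. ∎

**Lemma 2.** Let $\omega$ be invariant with $s(\omega)>c\ge0$, and let $m\ge1$. There is an invariant state $\omega_m$ with $c\le s(\omega_m)\le c+1/m$ and the following property. For every state $\psi\le2\omega_m$, invariant or not, and every $a$ supported on $k$ consecutive sites,
$$|\psi(a)-\omega(a)|\le\frac{4k}m\|a\|.\tag{3}$$

*Proof.* **Construction.** Let $\sigma$ be the density matrix of $\omega$ on $[1,m]$. By (F1), $S(\sigma)>mc$. Apply Lemma 1 with $q=d^m$ and $h=mc$, and fix $n$ so large that $\|\sigma_n-\sigma\|_1\le1/m$. Put $N=mn$ and $r=\lceil e^{cN}\rceil$.

Cut $\mathbb Z$ into *blocks* of length $N$, each consisting of $n$ *cells* of length $m$. Let $\rho$ be the product state with density matrix $P_n/r$ on every block. Define
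$$\rho_j=\rho\circ\tau_j,\qquad\omega_m=\frac1N\sum_{j=0}^{N-1}\rho_j .$$
Then $\omega_m$ is invariant. By (F1), $s(\omega_m)=N^{-1}\log r$. This lies in $[c,c+1/m]$, because $e^{cN}\le r\le2e^{cN}$.

**Splitting $\psi$.** We claim that every state $\psi\le2\omega_m$ can be written as
$$\psi=\sum_{j=0}^{N-1}\psi_j,\qquad0\le\psi_j\le\frac2N\rho_j.\tag{4}$$
Collect equal terms to write $\omega_m=\sum_iw_i\rho^{(i)}$, where the $\rho^{(i)}$ are the distinct states among the $\rho_j$. Let $(\pi_i,\Omega_i)$ be their GNS representations and vectors. Put $\Pi=\bigoplus_i\pi_i$ and $\Xi=\bigoplus_i\sqrt{w_i}\,\Omega_i$. Since $\psi\le2\omega_m$, there is $T\in\Pi(\mathfrak A)'$ with $0\le T\le2$ and $\psi=\langle\Xi,T\Pi(\cdot)\Xi\rangle$.

For local $b$, consider $b_L=L^{-1}\sum_{l=1}^L\tau_{lN}(b)$. Each $\rho^{(i)}$ is an $N$-periodic product over blocks, so in this state $b_L$ has mean $\rho^{(i)}(b)$ and variance $O(1/L)$. The bounded sequence $b_L$ also commutes asymptotically with every local observable. Hence
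$$\Pi(b_L)\to\bigoplus_i\rho^{(i)}(b)1\quad\text{strongly}.$$
The operator $T$ commutes with all these limits. Since the $\rho^{(i)}$ are distinct, $T=\bigoplus_iT_i$. So $\psi$ is a sum of positive functionals dominated by the $2w_i\rho^{(i)}$. Sharing each one equally among the indices $j$ with $\rho_j=\rho^{(i)}$ gives (4).

**The estimate.** Call $j$ *good* if $\tau_j(a)$ is supported in a single cell. For good $j$, take the copy of $P_n$ on the block containing that cell, and let $Q$ be its image under $\tau_{-j}$. By (2) and the invariance of $\omega$,
$$QaQ=\lambda_jQ,\qquad|\lambda_j-\omega(a)|\le\|a\|/m .$$
Since $\rho_j(1-Q)=0$, also $\psi_j(1-Q)=0$. By Cauchy–Schwarz,
$$\psi_j(a)=\psi_j(QaQ)=\lambda_j\psi_j(1).$$

At most $(k-1)n$ indices are not good. By (4), their weights $\psi_j(1)$ sum to at most $2(k-1)/m$. Therefore
$$|\psi(a)-\omega(a)|\le\sum_j|\psi_j(a)-\omega(a)\psi_j(1)|\le\frac{\|a\|}m+2\|a\|\,\frac{2(k-1)}m ,$$
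which gives (3). ∎

**Proof of Theorem A.** The space $K_c$ is compact and metrizable, and it contains the tracial state. For local $a$ and $\varepsilon>0$, put
$$C(a,\varepsilon)=\{\omega\in K_c:\ |\psi(a)-\omega(a)|\ge\varepsilon\text{ for some state }\psi\le2\omega\}.$$
This set is closed, being the projection of a compact set of pairs $(\omega,\psi)$. The set $K_{c+\varepsilon}$ is also closed.

We show that $C(a,\varepsilon)\cup K_{c+\varepsilon}$ has dense complement in $K_c$. The tracial state has mean entropy $\log d>c$. Mixing with it shows that the states $\omega$ with $s(\omega)>c$ are dense in $K_c$. For such an $\omega$, take the states $\omega_m\in K_c$ of Lemma 2.

Inequality (3) with $\psi=\omega_m$ shows that $\omega_m\to\omega$. Using (3) twice gives
$$|\psi(a)-\omega_m(a)|\le8k\|a\|/m\quad\text{for all states }\psi\le2\omega_m.$$
Also $s(\omega_m)\le c+1/m$. So $\omega_m\notin C(a,\varepsilon)\cup K_{c+\varepsilon}$ for large $m$, as required.

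Now let $a$ run through a countable norm-dense set of local observables, and $\varepsilon$ through $1,\frac12,\frac13,\dots$. By Baire's theorem, the states outside all the sets $C(a,\varepsilon)\cup K_{c+\varepsilon}$ form a dense $G_\delta$ in $K_c$. They are exactly the $\varphi\in K_c$ such that $s(\varphi)=c$ and the only state $\psi\le2\varphi$ is $\varphi$ itself.

The last condition is equivalent to purity, because $\psi\le2\varphi$ holds exactly when $\varphi=\frac12(\psi+\psi')$ for some state $\psi'$. ∎

## 4. A direct proof that duality fails

When the mean entropy is nearly maximal, rotating one spin is almost invisible to $\mathfrak M_R$ but almost perfectly visible to $\mathfrak M_L'$.

For an invariant state $\varphi$, define a normal state on $B(\mathcal H)$ by
$$\bar\varphi=\int\varphi(v^*\cdot v)\,dv,$$
where $dv$ is Haar measure on the unitary group of site $1$. On a finite system containing site $1$, this operation replaces that site by an independent, maximally mixed spin.

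**Proposition 3.** Let $\varphi$ be invariant and put $\varepsilon=\sqrt{2(\log d-s(\varphi))}$. Let $u$ be a traceless unitary at site $1$, and let $f=\varphi-\varphi(u^*\cdot u)$. Then
$$\|f\|_{\mathfrak M_R}\le2\varepsilon,\qquad\|f\|_{\mathfrak M_L'}\ge2-2\varepsilon .$$

*Proof.* Let $I$ be an interval of length $\ell$ with site $1$ as an endpoint. By (F1), the restrictions to $I$ satisfy
$$D(\varphi_I\|\bar\varphi_I)=\log d-(S_\ell-S_{\ell-1})\le\varepsilon^2/2 .$$
By (F3), $\|\varphi-\bar\varphi\|_{\mathfrak A_I}\le\varepsilon$.

First take $I=[1,n]$. Conjugation by $u$ preserves both $\mathfrak R_n$ and $\bar\varphi$. Hence $\|f\|_{\mathfrak R_n}\le2\varepsilon$.

Next take $I=[-n,1]$. For $a\in\mathfrak L_n$ we have $\bar\varphi(au)=0$, so $|\langle\Omega,a\,u\Omega\rangle|\le\varepsilon\|a\|$. Applying (F4) to $\Omega$ and $u\Omega$ gives $\|f\|_{\mathfrak L_n'}\ge2-2\varepsilon$.

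Let $n\to\infty$ and use (1). ∎

**Disproof of (KMSW).** By Theorem A there is an invariant pure state with $s(\varphi)>\log d-\frac18$. For this state $\varepsilon<\frac12$, so
$$\|f\|_{\mathfrak M_R}<1<\|f\|_{\mathfrak M_L'}.$$
Thus $\mathfrak M_R\ne\mathfrak M_L'$. ∎

The abstract of [1] mentions the assumption that $\mathfrak M_R$ is not of type I. Every pure counterexample satisfies it. Indeed, purity makes $\mathfrak M_R$ a factor. If it were $B(\mathcal H_1)\otimes1$, irreducibility would force $\mathfrak M_L=1\otimes B(\mathcal H_2)$, and duality would hold.

## 5. Proof of Theorem B

### 5.1 Zero mean entropy implies duality

For two density matrices, put
$$\chi=S\big(\tfrac12(\rho_0+\rho_1)\big)-\tfrac12S(\rho_0)-\tfrac12S(\rho_1).$$
We need the following well-known bounds. A sharper upper bound is in [14].

**Lemma 4.** $\ \frac18\|\rho_0-\rho_1\|_1^2\le\chi\le\frac12\|\rho_0-\rho_1\|_1$.

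*Proof.* Write the two states as $\rho\pm\Delta$, so that $\chi=\frac12\sum_\pm D(\rho\pm\Delta\|\rho)$. The lower bound is (F3).

For the upper bound, assume by continuity that both states are invertible. The derivative of the logarithm at $\rho$ in the direction $\Delta$ is
$$G=\int_0^\infty(\rho+t)^{-1}\Delta(\rho+t)^{-1}dt .$$
Since $-\rho\le\Delta\le\rho$, we have $\|G\|\le1$. Operator concavity gives $\log(\rho\pm\Delta)-\log\rho\le\pm G$. Hence $\chi\le\operatorname{Tr}\Delta G\le\|\Delta\|_1$. ∎

Assume $s(\varphi)=0$. We show that normal states which agree on $\mathfrak M_R$ also agree on $\mathfrak M_L'$.

Consider two states on $B(\mathcal H)$ given by finite sums
$$\psi_z=\sum_i\varphi(x_{zi}^*\cdot x_{zi})\qquad(z=0,1)$$
with local $x_{zi}$. Since $\Omega$ is cyclic, such states are norm dense among the normal states. Choose $X=[-k,k]$ containing the supports of all the $x_{zi}$. For $n>k$, put
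$$A=[-n,-k-1],\qquad B=[k+1,n],\qquad R=[1,n],$$
and let $E$ be the exterior of $[-n,n]$.

**Step 1: a vanishing entropy difference.** The vector $\Omega$ defines a pure state on $AXBE$, so $S(BE)=S(AX)$ and $S(XBE)=S(A)$. By (F1), as $n\to\infty$,
$$\delta_n:=S(E|B)_\varphi-S(E|XB)_\varphi=2(S_{n+k+1}-S_{n-k})\longrightarrow2(2k+1)\,s(\varphi)=0.\tag{5}$$

**Step 2: preparing $\psi_0$ and $\psi_1$ by a measurement on $X$.** Choose $p>0$, independent of $n$, such that $p\sum_{z,i}x_{zi}^*x_{zi}\le\frac12$. Consider the measurement with Kraus operators $\sqrt p\,x_{zi}$ for the outcomes $z=0,1$, and
$$\Big(1-p\sum_{z,i}x_{zi}^*x_{zi}\Big)^{1/2}$$
for a third outcome $z=2$. In the state $\varphi$, each outcome $z=0,1$ has probability $p$ and leaves the state $\psi_z$. The third outcome leaves some state $\psi_2$.

Put $g(\psi)=S(E|R)_\psi$. Apply three channels in succession, starting from $XB$:

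1. Measure, record the outcome, and discard the sites $[-k,0]$.
2. Merge the recorded outcomes $0$ and $1$.
3. Discard everything except $B$.

None of them changes the state on $BE$. By (F2),
$$\begin{aligned}
S(E|XB)_\varphi&\le p\,g(\psi_0)+p\,g(\psi_1)+(1-2p)\,g(\psi_2)\\
&\le2p\,g\big(\tfrac12(\psi_0+\psi_1)\big)+(1-2p)\,g(\psi_2)\\
&\le S(E|B)_\varphi .
\end{aligned}$$
The total increase is $\delta_n$. The increase in the middle inequality is $2p(\chi_{RE}-\chi_R)$, where $\chi$ is computed from the restrictions of $\psi_0,\psi_1$ to the indicated system. Thus
$$\chi_{RE}\le\chi_R+\frac{\delta_n}{2p}.\tag{6}$$

**Step 3: conclusion.** We have $\mathfrak M_L'\subset\mathfrak L_n'$ and $\mathfrak R_n\subset\mathfrak M_R$. So Lemma 4 and (6) give
$$\tfrac18\|\psi_0-\psi_1\|_{\mathfrak M_L'}^2\le\tfrac12\|\psi_0-\psi_1\|_{\mathfrak M_R}+\frac{\delta_n}{2p}.$$
Letting $n\to\infty$, we obtain
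$$\|\psi_0-\psi_1\|_{\mathfrak M_L'}^2\le4\,\|\psi_0-\psi_1\|_{\mathfrak M_R}.\tag{7}$$
By density, (7) holds for all pairs of normal states.

Let $f$ be a hermitian normal functional vanishing on $\mathfrak M_R$. Since $f(1)=0$, it is a multiple of a difference of two normal states. By (7), it vanishes on $\mathfrak M_L'$. Taking real and imaginary parts extends this to all normal functionals vanishing on $\mathfrak M_R$. As $\mathfrak M_R$ is $\sigma$-weakly closed, Hahn–Banach gives $\mathfrak M_L'=\mathfrak M_R$. ∎

### 5.2 Duality implies zero mean entropy

Let $\bar\varphi$ be as in Section 4. We prove that every invariant state satisfies
$$s(\varphi)=\frac14\int_0^\infty\Big(\|\varphi-t\bar\varphi\|_{\mathfrak M_L'}-\|\varphi-t\bar\varphi\|_{\mathfrak M_R}\Big)\frac{dt}t.\tag{8}$$

For $n\ge2$, take $A=[-n,0]$, $X=\{1\}$ and $B=[2,n]$. Let $E$ be the exterior of $[-n,n]$. With all entropies computed in the pure state $\Omega$ on $AXBE$,
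$$\begin{aligned}
D(\varphi_{XB}\|\bar\varphi_{XB})&=\log d-S(X|B),\\
D(\varphi_{XBE}\|\bar\varphi_{XBE})&=\log d-S(X|BE)=\log d+S(X|A).
\end{aligned}$$
Subtracting and applying (F5) gives
$$S(X|A)+S(X|B)=\frac12\int_0^\infty\Big(\|\varphi-t\bar\varphi\|_{\mathfrak L_n'}-\|\varphi-t\bar\varphi\|_{\mathfrak R_n}\Big)\frac{dt}t .$$
By (F1), the left side tends to $2s(\varphi)$. The integrands are nonnegative, decrease with $n$, and have finite integrals. Dominated convergence and (1) now give (8).

If Haag duality holds, the integrand in (8) vanishes, so $s(\varphi)=0$. This proves Theorem B. The Corollary follows from Theorems A and B. ∎
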